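\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rw}{rw}
\newcommand{\LC}{\mathsf{C}}
\newcommand{\ov}{\overline}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\FD}{\mathfrak D}

\title{Identification and Fixed-Parameter Canonisation\\for Graphs of Bounded Rank Width}
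\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every graph of rank width at most $k$ is identified by the
Weisfeiler-Leman algorithm of dimension $2k+3$. Grohe and Neuen proved the
bound $3k+4$, and the best bound known so far was $3k+1$.

We also show that a canonical form of an $n$-vertex graph of rank width at most
$k$ can be computed in time $F(k)\cdot n^{c}$, where $F$ is an elementary
function and $c$ is an absolute constant. Hence graph isomorphism is
fixed-parameter tractable when parameterised by rank width or by clique width.
This answers a question of Grohe and Neuen. In the previous polynomial-time
algorithms, the exponent of $n$ grows at least linearly with $k$.
\end{abstract}

\section{Introduction}

A graph has small rank width if it can be taken apart recursively along cuts
whose adjacency matrices have small rank over $\mathbb F_2$. The parameter is
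due to Oum and Seymour~\cite{OumS06}. It is bounded on the same graph classes
as clique width~\cite{CourcelleO00}, and these include all classes of bounded
tree width as well as many classes of dense graphs.

This paper is about isomorphism testing and canonisation on such classes. Grohe
and Schweitzer~\cite{GroheS15} found the first isomorphism test that runs in
polynomial time for each fixed rank width $k$. Grohe and Neuen~\cite{GroheN23}
then proved that the Weisfeiler-Leman (WL) algorithm of dimension $3k+4$
\emph{identifies} each graph of rank width at most $k$, that is, tells it apart
from all non-isomorphic graphs. This gave isomorphism testing and canonisation
in time $n^{O(k)}$. The dimension was lowered to $3k+3$ by Levet, Rombach and
Sieger~\cite{LevetRS24}, and recently to $3k+1$ by
Kalampakas~\cite{Kalampakas26}, who also obtained $2k+2$ for linear rank width
$k$. Our first result reduces the leading coefficient of both bounds.

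\begin{theorem}\label{thm:wl}
Graphs of rank width at most $k$ are identified by the Weisfeiler-Leman
algorithm of dimension $2k+3$. For graphs of linear rank width at most $k$,
dimension $k+4$ suffices.
\end{theorem}

Both bounds are smaller than those of~\cite{Kalampakas26} for all $k\ge3$. In
logical terms, the first one says the following.

\begin{corollary}
Each graph of rank width at most $k$ is definable up to isomorphism in
first-order logic with counting, using $2k+4$ variables.
\end{corollary}

The earlier proofs control a cut by pebbling a linear basis on each of its two
sides. We keep a basis on the outer side only. The inner side is then a
\emph{module} of a coloured graph, and we show that an indecomposable module is
definable from any one of its vertices.

The dimension needed for rank width $k\ge4$ is at least
$\lfloor k/2\rfloor$~\cite{Kalampakas26}, so running the WL algorithm cannot
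remove $k$ from the exponent of the running time. For tree width, this was
achieved with other methods by Lokshtanov, Pilipczuk, Pilipczuk and
Saurabh~\cite{LokshtanovPPS17}. Grohe and Neuen~\cite{GroheN23} asked whether
isomorphism is also fixed-parameter tractable for rank width. The question has
remained open (see, for example,~\cite{AbiadCJSZ26}), and even a running time of
$n^{\operatorname{polylog}(k)}$ was posed as a problem in~\cite{GroheN21}. The
best previous bound for fixed $k$ is $O(n^{3k+2}\log n)$~\cite{Kalampakas26}.
Our second result answers the question, also for canonisation.

\begin{theorem}\label{thm:fpt}
There is a deterministic algorithm that, given $k\ge1$ and an $n$-vertex graph
of rank width at most $k$, computes a canonical form of the graph in time
$F(k)\cdot n^{c}$. Here $c$ is an absolute constant and
$F(k)=2^{2^{2^{2^{O(k)}}}}$.
\end{theorem}

Rank width never exceeds clique width, and it can be approximated in
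fixed-parameter time~\cite{OumS06}. So we obtain the following.

\begin{corollary}
Graph isomorphism is fixed-parameter tractable when parameterised by rank
width, and when parameterised by clique width.
\end{corollary}

As in~\cite{GroheS15,LokshtanovPPS17,OtachiS14}, we compute an
isomorphism-invariant family of decompositions and apply dynamic programming.
The difficulty is to keep this family small. A long cycle has no invariant cut,
so some choices must be made, and nested choices multiply. We show that every
graph of bounded rank width has an invariant partition from whose parts it can
be assembled with bounded width, after choosing at most four vertices or one of
boundedly many orderings. \emph{The parts do not depend on the choice.} Each of
them is therefore processed only once.

To find the partition, we select a rank at which cuts become much more balanced
than at all smaller ranks. Size thresholds of this kind also appear
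in~\cite{GroheS15}. Either there are few most balanced cuts of this rank, or
averaging them yields few invariant cuts, or they cross to form a
\emph{flower}. Flowers come from matroid
theory~\cite{OxleySW04,AikinO08,ClarkW13}. Siebertz~\cite{Siebertz26} recently
used them to define decompositions of graphs of bounded clique width by monadic
second-order transductions. Such a transduction may guess a colouring, so it
does not by itself provide a small invariant family.

Section~\ref{sec:prelim} collects notation and known results. Modules are
studied in Section~\ref{sec:modules} and used for Theorem~\ref{thm:wl} in
Section~\ref{sec:wl}. Section~\ref{sec:divisions} constructs the invariant
partition, and Section~\ref{sec:canon} derives Theorem~\ref{thm:fpt}. The
proofs of the two theorems can be read independently.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs}

Our graphs are finite, simple and undirected. They may carry vertex colours,
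which isomorphisms have to preserve. For a graph $G$ we write $V=V(G)$, $n=|V|$
and $\ov X=V\setminus X$. Two vertices \emph{agree on} a set $U$ if they have
the same neighbours in $U$. For $u,v\in X$ we write $u\approx_X v$ if they
agree on $\ov X$. The \emph{atoms} of a family of subsets of $X$ are the
classes of elements of $X$ that lie in exactly the same members of the family.

\subsection{Rank Width}

Let $M$ be the adjacency matrix of $G$ over $\mathbb F_2$, and let $M[A,B]$ be
its submatrix with rows $A$ and columns $B$. The \emph{cut rank} of
$X\subseteq V$ is $\rho(X)=\rho_G(X)\coloneqq\rk M[X,\ov X]$. The relation
$\approx_X$ has at most $2^{\rho(X)}$ classes. Every matrix $N$ satisfies
\begin{equation}\label{eq:rank}
\rk N[A,B]+\rk N[A',B']\ge\rk N[A\cap A',B\cup B']+\rk N[A\cup A',B\cap B']
\end{equation}
(see~\cite{OumS06}). Hence $\rho$ is \emph{submodular}:
$\rho(X)+\rho(Y)\ge\rho(X\cap Y)+\rho(X\cup Y)$. Since
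$\rho(X)=\rho(\ov X)$, each of $X\cap Y$, $X\cup Y$ and $X\setminus Y$ has cut
rank at most $\rho(X)+\rho(Y)$. For $Y\subseteq X$ we have
\begin{equation}\label{eq:induced}
\rho_{G[X]}(Y)\le\rho_G(Y)\le\rho_{G[X]}(Y)+\rho_G(X).
\end{equation}

A \emph{rank decomposition} $(T,\gamma)$ assigns a set $\gamma(t)\subseteq V$
to each node of a rooted binary tree $T$. The root receives $V$, the leaves
receive singletons, and the set of an inner node is the disjoint union of the
sets of its two children. The \emph{rank width} $\rw(G)$ is the least possible
value of $\max_t\rho(\gamma(t))$. For \emph{linear rank width}, every inner
node must have a leaf as a child. Rank width does not increase when passing to
an induced subgraph.

\begin{lemma}\label{la:balanced}
Let $\rw(G)\le k$ and $U\subseteq V$, and let $a$ be an integer with
$2\le a\le|U|$. Then there is a set $Y$ with $\rho(Y)\le k$ and
$a\le|Y\cap U|\le2a-2$.
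\end{lemma}

\begin{proof}
In an optimal decomposition, take a minimal set $\gamma(t)$ that contains at
least $a$ elements of $U$.
\end{proof}

We use two facts about submodular functions. The minimisers of such a function
are closed under intersection, and the least one can be found in polynomial
time~\cite{Schrijver00}. Moreover, the Lov\'asz extension of a submodular
function is convex~\cite{Lovasz83}. By Jensen's inequality, if $Y$ is a random
subset of $V$ and $p(v)=\Pr[v\in Y]$, then
\begin{equation}\label{eq:lovasz}
\int_0^1\rho(\{v\mid p(v)>t\})\,dt\le\mathbb E[\rho(Y)].
\end{equation}

The next lemma is a routine dynamic programme in the spirit
of~\cite{CourcelleMR01}. Its proof is in Appendix~\ref{sec:counting}.
Throughout the paper, the constant in $n^{O(1)}$ is absolute.

\begin{lemma}\label{la:count}
Given a graph of rank width at most $k$, where $k\ge1$, sets $A,B\subseteq V$,
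and integers $j\le k$ and $s$, we can count the sets $Y$ with
$A\subseteq Y\subseteq\ov B$, $|Y|=s$ and $\rho(Y)\le j$ in time
$2^{2^{O(k^2)}}n^{O(1)}$.
\end{lemma}

\subsection{The Weisfeiler-Leman Algorithm}

We only need the logical description of the algorithm. Let $\LC^m$ be
first-order logic with counting quantifiers and $m$ variables. We write
$G\equiv_m H$ if $G$ and $H$ satisfy the same $\LC^m$-sentences. For tuples
$\bar a$ in $G$ and $\bar a'$ in $H$ of the same length, at most $m$, we write
$\bar a\equiv_m\bar a'$ if they satisfy the same $\LC^m$-formulas, that is, if
they have the same \emph{$\LC^m$-type}.

\begin{theorem}[\cite{CaiFI92,Hella96,ImmermanL90}]\label{thm:game}
Let $m\ge2$.
\begin{enumerate}
\item The $(m-1)$-dimensional WL algorithm fails to distinguish $G$ and $H$ if
and only if $G\equiv_mH$.
\item If $\bar a\equiv_m\bar a'$ and $|\bar a|<m$, then some bijection
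$\sigma\colon V(G)\to V(H)$ satisfies $\bar av\equiv_m\bar a'\sigma(v)$ for all
$v$.
\item Conversely, $G\equiv_mH$ holds if there is a nonempty relation between
tuples of length at most $m$ that consists of partial isomorphisms, is closed
under deleting corresponding entries, and has the extension property in (2).
\end{enumerate}
\end{theorem}

A relation as in (3) is a winning strategy for Duplicator in the bijective
$m$-pebble game. Combining strategies shows that $\equiv_m$ is preserved by
disjoint unions. The following converse is well known.

\begin{lemma}\label{la:components}
If $G\equiv_3H$, then there is a bijection $C\mapsto C'$ between their
connected components such that $G[C]\equiv_3H[C']$ for all $C$.
\end{lemma}

\begin{proof}
On graphs of a given order, reachability is definable with three variables. So
if $x\equiv_3x'$, then Duplicator's bijections map the component of $x$ onto
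that of $x'$ as long as some pebble pair lies in these components. By retaining
the last such pair until the next one is placed, she wins the game on the two
components. Every type occurs equally often in $G$ and $H$. Hence the
components of each $\equiv_3$-class cover equally many vertices in both graphs,
and so there are equally many of them.
\end{proof}

A colouring is \emph{equitable} if vertices of equal colour have equally many
neighbours in each colour class. We write $\chi_{\bar a}$ for the result of
colour refinement after individualising the entries of $\bar a$. It is the
coarsest equitable colouring that refines the input colouring and gives each
entry of $\bar a$ its own colour. Its colours are named in the same way in all
graphs, and they are definable with two variables in addition to those for
$\bar a$~\cite{ImmermanL90}.

\subsection{Canonisation}

A construction is \emph{invariant} if every isomorphism between two inputs maps
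the first output to the second. Given a linear order of $V(G)$, the
corresponding \emph{ordered copy} of $G$ is obtained by renaming the $i$th
vertex to $i$. We compare ordered copies lexicographically. A \emph{canonical
form} on a graph class assigns an ordered copy to each graph of the class, so
that isomorphic graphs receive the same copy.

\section{Modules and Flip Functions}\label{sec:modules}

In this section $G$ is an arbitrary graph with an equitable colouring $\chi$.

\begin{definition}
A set $Z\subseteq V$ is a \emph{$\chi$-module}, or just a \emph{module}, if any
two vertices of $Z$ of equal colour agree on $\ov Z$. A nonempty module is
\emph{indecomposable} if it is not the disjoint union of two nonempty modules.
\end{definition}

With a single colour this is the usual notion of a module. Versions with
several classes have been used before in connection with clique width (see, for
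example,~\cite{Rao08}). What matters here is that $\chi$ is equitable.

A module remains a module when $\chi$ is refined. Intersections of modules are
modules, so any two vertices $u,v$ lie in a least module $\langle u,v\rangle$.
If $Z$ is a module, then $\chi$ is also equitable on $G[Z]$.

Following~\cite{GroheN23}, a \emph{flip function} is a symmetric map $f$ from
pairs of colours to $\{0,1\}$. The graph $G^f$ arises by reversing the
adjacency of all distinct $u,v$ with $f(\chi(u),\chi(v))=1$. Applying the same
flip function to two coloured graphs preserves $\equiv_m$. If $Z$ is a module,
then so is every component of $G[Z]^f$, because the edges of $G$ between
different components are prescribed by $f$. The next lemma is a converse. Its
proof is essentially that of~\cite[Lemma~3.6]{GroheN23}.

\begin{lemma}\label{la:flip}
If a module $Z$ is the disjoint union of modules $I$ and $J$, then there is a
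flip function $f$ such that $G[Z]^f$ has no edge between $I$ and $J$.
\end{lemma}

\begin{proof}
For colour classes $K,K'$, either all or none of the edges between $I\cap K$
and $J\cap K'$ are present. We define $f$ accordingly. The only possible
conflict is that $K\ne K'$ both meet $I$ and $J$, there are no edges between
$I\cap K$ and $J\cap K'$, and all edges between $I\cap K'$ and $J\cap K$ are
present.

In that case the neighbourhood in $Z\cap K'$ of a vertex of $I\cap K$ is
contained in $I\cap K'$, while that of a vertex of $J\cap K$ contains
$I\cap K'$. As $\chi$ is equitable on $G[Z]$, both equal $I\cap K'$. So the
vertices of $I\cap K'$ are adjacent to all of $Z\cap K$. Those of $J\cap K'$
are not, a contradiction.
\end{proof}

\begin{lemma}\label{la:absorb}
Let $C$ be an indecomposable module. Let $D$ be a module that contains two
vertices of equal colour, one in $C$ and one outside $C$. Then $C\subseteq D$.
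\end{lemma}

\begin{proof}
Let $I$ be the set of vertices of $C\cap D$ whose colour occurs in
$D\setminus C$, and let $J=C\setminus I$. By assumption $I\ne\emptyset$. Let
$z\in I$ and $w\in D\setminus C$ have equal colour. We show that they agree on
$J$.

They agree on $J\setminus D$ because $D$ is a module. Now let $K$ be the colour
class of a vertex of $J\cap D$. Then $K\cap D\subseteq C$. Since $w\notin C$,
the vertex $w$ is adjacent to all or to none of $K\cap D$. The vertices $z$ and
$w$ have equally many neighbours in $K\cap D$, so they agree on this set.

Two vertices of $I$ of equal colour can be compared with the same $w$, so they
agree on $J$. Two vertices of $J$ of equal colour agree on $\ov C$, hence on
every $w$ as above, and hence on every $z\in I$. Thus $I$ and $J$ are modules.
It follows that $J=\emptyset$.
\end{proof}

For $s\ge1$, write $u\to_s z$ if there is a vertex $v$ with $\chi(v)=\chi(u)$,
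$|\langle u,v\rangle|\le s$ and $z\in\langle u,v\rangle$. Let $S_s(x)$ be the
set of vertices reachable from $x$ along $\to_s$.

\begin{lemma}\label{la:definable}
If $C$ is an indecomposable module and $x\in C$, then $C=S_{|C|}(x)$. Moreover,
for given $n$ and $s$ and a given finite set of colours, the relation
$z\in S_s(x)$ is defined by one $\LC^4$-formula on all coloured graphs of order
$n$.
\end{lemma}

\begin{proof}
Let $s=|C|$ and $S=S_s(x)$. Consider $u\in C$ and a vertex $v$ of the same
colour. If $v\in C$, then $\langle u,v\rangle\subseteq C$. Otherwise
$|\langle u,v\rangle|>s$ by Lemma~\ref{la:absorb}. Hence $S\subseteq C$, and
$S$ contains $\langle u,v\rangle$ for all $u\in S$ and $v\in C$ of equal
colour. So $S$ is a module and a union of colour classes of $G[C]$.

A vertex of $C\setminus S$ is therefore adjacent to all or to none of each
colour class of $G[S]$. As $\chi$ is equitable on $G[C]$, the outcome depends
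only on the colour of the vertex. Thus $C\setminus S$ is a module, and $S=C$.

The set $\langle u,v\rangle$ is obtained from $\{u,v\}$ in at most $n$ rounds.
Each round adds the vertices that have a neighbour and a non-neighbour of equal
colour in the current set. This is expressible with two variables besides
$u,v$. So $\to_s$ is definable in $\LC^4$, and reachability along it needs no
further variable.
\end{proof}

\section{The Weisfeiler-Leman Dimension}\label{sec:wl}

A \emph{basis for} $X\subseteq V$ is a tuple $\bar b$ of vertices of $\ov X$
whose rows form a basis of the row space of $M[\ov X,X]$. It is the outer half
of a split pair in the sense of~\cite{GroheN23}.

\begin{lemma}\label{la:basis}
Let $\bar b$ be a basis for $X$.
\begin{enumerate}
\item The set $X$ is a $\chi_{\bar b}$-module.
\item For every tuple $\bar a$ of vertices of $\ov X$, the colouring
$\chi_{\bar b}$ refines $\chi_{\bar a}$ on $X$.
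\item If $X$ is the disjoint union of $X_1$ and $X_2$, then there are bases
$\bar b_i$ for $X_i$ such that $\bar b,\bar b_1,\bar b_2$ together contain at
most $\rho(X_1)+\rho(X_2)$ distinct vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Vertices of $X$ of equal colour agree on $\bar b$, and by linearity they
agree on $\ov X$.

(2) Partition $X$ according to $\chi_{\bar b}$, and $\ov X$ into singletons. By
(1), this is an equitable partition of $G$. It refines the input colouring and
individualises $\bar a$, so it refines $\chi_{\bar a}$.

(3) Let $r_i=\rk M[\ov X,X_i]$. Then $r_1+r_2\ge\rho(X)$. We can choose $r_i$
entries of $\bar b$ whose rows are independent on $X_i$, and extend them to a
basis for $X_i$ by $\rho(X_i)-r_i$ vertices. The total number of vertices is at
most $\rho(X)+\rho(X_1)-r_1+\rho(X_2)-r_2$.
\end{proof}

Theorem~\ref{thm:wl} follows from the next theorem, with $p=2k$ for rank width
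and $p=k+1$ for linear rank width.

\begin{theorem}
Suppose $G$ has a rank decomposition $(T,\gamma)$ with
$\rho(\gamma(t_1))+\rho(\gamma(t_2))\le p$ for all siblings $t_1,t_2$. Then the
$(p+3)$-dimensional WL algorithm identifies $G$.
\end{theorem}

The proof uses two colourings. Logical types tell us which vertices can be
matched in the pebble game, but the isomorphisms we construct only have to
preserve the coarser colouring given by colour refinement. This allows us to
forget the pebbles inside the current set.

\begin{proof}
Let $m=p+4$ and suppose $G\equiv_mH$. We have to show $G\cong H$. For a tuple
$\bar a$ of length at most $p$ in either graph, let $\tau_{\bar a}(v)$ be the
$\LC^m$-type of $\bar av$. For each subtuple $\bar b$ of $\bar a$, this type
determines $\tau_{\bar b}(v)$ and $\chi_{\bar b}(v)$, by the same rule in both
graphs.

\begin{claim}\label{cl:main}
Let $X=\gamma(t)$, let $\bar b$ be a basis for $X$, and let
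$\bar b\equiv_m\bar b'$. Let $Z\subseteq X$ be a $\chi_{\bar b}$-module of $G$,
and let $Z'$ be a $\chi_{\bar b'}$-module of $H$. If
$(G[Z],\tau_{\bar b})\equiv_3(H[Z'],\tau_{\bar b'})$, then
$(G[Z],\chi_{\bar b})\cong(H[Z'],\chi_{\bar b'})$.
\end{claim}

By Theorem~\ref{thm:game}, the hypothesis holds at the root for the empty
tuples, $Z=V(G)$ and $Z'=V(H)$. So it suffices to prove the claim. We use
induction on $|X|+|Z|$. Note that $|Z|=|Z'|$. The case $|Z|\le1$ is clear, so
let $|Z|\ge2$.

\medskip\noindent\textit{Case 1: $Z$ or $Z'$ is decomposable.}
By Lemma~\ref{la:flip}, some flip function $f$ on the $\chi_{\bar b}$-colours
disconnects $G[Z]$ or $H[Z']$. Apply Lemma~\ref{la:components} to $G[Z]^f$ and
$H[Z']^f$, coloured by $\tau_{\bar b}$ and $\tau_{\bar b'}$, and then undo the
flip. This partitions $Z$ and $Z'$ into smaller modules, which are paired so
that each pair satisfies the hypothesis of the claim. By induction, each pair
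has an isomorphism that preserves $\chi_{\bar b}$. The edges between different
modules are prescribed by $f$, so these isomorphisms combine to the desired
one.

\medskip\noindent\textit{Case 2: $Z$ and $Z'$ are indecomposable.}
Let $X_1,X_2$ be the sets at the children of $t$, and let $Z_i=Z\cap X_i$.
Choose bases $\bar b_1,\bar b_2$ by Lemma~\ref{la:basis}(3). Let $\bar c$ list
the at most $p$ vertices of $\bar b,\bar b_1,\bar b_2$. By hypothesis, there
are $x\in Z$ and $x'\in Z'$ with $\bar bx\equiv_m\bar b'x'$. Extend this to
$\bar cx\equiv_m\bar c'x'$, and let $\bar b_i'$ be the subtuple of $\bar c'$
that corresponds to $\bar b_i$.

By Lemma~\ref{la:definable}, one formula with $|\bar b|+4\le m$ variables
defines $Z$ from $\bar bx$ and $Z'$ from $\bar b'x'$. So while $\bar cx$ and
$\bar c'x'$ are pebbled, Duplicator's bijections map $Z$ onto $Z'$. Three
pebbles remain free. Hence
\[
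(G[Z],\tau_{\bar c})\equiv_3(H[Z'],\tau_{\bar c'}).
\]
The sets $Z,Z_1,Z_2$ are $\chi_{\bar c}$-modules by Lemma~\ref{la:basis}(1).
Lemma~\ref{la:flip} gives a flip function $f$ on the $\chi_{\bar c}$-colours
for which $Z_1$ and $Z_2$ are unions of components of $G[Z]^f$. Pairing
components by Lemma~\ref{la:components}, we split $Z'$ into sets $Z_1',Z_2'$
that are not joined by an edge of $H[Z']^f$ and satisfy
\begin{equation}\label{eq:children}
(G[Z_i],\tau_{\bar c})\equiv_3(H[Z_i'],\tau_{\bar c'})\qquad(i=1,2).
\end{equation}
Call $u\in Z_i$ and $u'\in Z_i'$ \emph{partners} if
$\tau_{\bar c}(u)=\tau_{\bar c'}(u')$. Every vertex of $Z_i$ or $Z_i'$ has a
partner. If $u\in Z_1$ and $z\in Z_2$ have partners $u'$ and $z'$, then
\begin{equation}\label{eq:partners}
uz\in E(G)\iff u'z'\in E(H),
\end{equation}
since both adjacencies are prescribed by $f$.

Two vertices of $Z_i$ of equal $\chi_{\bar b_i}$-colour have equal
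$\chi_{\bar b}$-colour by Lemma~\ref{la:basis}(2). So they agree both on
$\ov{X_i}$ and on $\ov Z$, and $Z_i$ is a $\chi_{\bar b_i}$-module. Now take
two vertices of $Z_i'$ of equal $\chi_{\bar b_i'}$-colour. Passing to partners
shows that they have equal $\chi_{\bar b'}$-colour, so they agree outside $Z'$.
By \eqref{eq:partners} they also agree on $Z'_{3-i}$. Thus $Z_i'$ is a
$\chi_{\bar b_i'}$-module.

By \eqref{eq:children} and the induction hypothesis for $X_i$, there are
isomorphisms
\[
\varphi_i\colon(G[Z_i],\chi_{\bar b_i})\cong(H[Z_i'],\chi_{\bar b_i'}).
\]
Let $u\in Z_i$ have the partner $u'$. Then $\varphi_i(u)$ and $u'$ have equal
$\chi_{\bar b_i'}$-colour. By the previous paragraph, they have equal
$\chi_{\bar b'}$-colour and agree on $Z'_{3-i}$. So $\varphi_1\cup\varphi_2$
preserves $\chi_{\bar b}$, and by \eqref{eq:partners} it preserves adjacency
between $Z_1$ and $Z_2$. This proves Claim~\ref{cl:main} and the theorem.
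\end{proof}

\section{Divisions and Flowers}\label{sec:divisions}

We turn to Theorem~\ref{thm:fpt}. From now on $k\ge1$. We need decompositions
in which a node may have many children, and we measure their width as
in~\cite{GroheS15}.

\begin{definition}
A \emph{hierarchy on} $X\subseteq V$ is a family $\CH$ of nonempty subsets of
$X$ such that $X\in\CH$, any two members are nested or disjoint, and each
non-minimal member is the union of its \emph{children}, the maximal members
properly contained in it. The minimal members are the \emph{leaves}. The
\emph{width} of $\CH$ is the largest cut rank of a union of some children of
one member.

A \emph{division of} $X$ is a nonempty set of hierarchies on $X$ that all have
the same leaves, of which there are at least two. These leaves are the
\emph{parts} of the division. Its \emph{width} is the largest width of its
hierarchies.
\end{definition}

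A nonempty family $\CU$ of nonempty proper subsets of $X$ gives a division
$\FD(\CU)$ as follows. For each ordering $U_1,\dots,U_q$ of $\CU$, take the
hierarchy that consists of the atoms of $\{U_1,\dots,U_i\}$ for all
$0\le i\le q$. Its leaves are the atoms of $\CU$, and every other member has
exactly two children. If $X=V$, the width is at most $\sum_{U\in\CU}\rho(U)$.

\begin{theorem}\label{thm:division}
Given $k$ and a graph $G$ with $n\ge2$ and $\rw(G)\le k$, we can compute an
invariant division of $V$ of width at most $w_0(k)=2^{2^{O(k)}}$ in time
$2^{2^{2^{O(k)}}}n^{O(1)}$.
\end{theorem}

The proof occupies the rest of this section. We make no attempt to optimise the
constants.

\subsection{Tight Sets}

Let $\mu(Y)=|Y|/n$ be the \emph{measure} of $Y\subseteq V$, and let
$\varepsilon=10^{-9}$. Put $\beta_{-1}=0$ and
\[
\beta_j=\max\{\mu(Y)\mid\rho(Y)\le j,\ \mu(Y)\le1/2\}\qquad(0\le j\le k).
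\]
We have $\beta_k\ge1/3$. For $n\le3$ a singleton shows this, and otherwise we
apply Lemma~\ref{la:balanced} with $U=V$ and $a=\lceil n/3\rceil$.

Let $\ell$ be the largest $j\in\{0,\dots,k\}$ with
$\beta_{j-1}\le\varepsilon\beta_j^2$; note that $j=0$ qualifies. Put
\[
\beta=\beta_\ell\qquad\text{and}\qquad\eta=\varepsilon\beta^2.
\]
For $j>\ell$ we have $\varepsilon\beta_{j-1}>(\varepsilon\beta_j)^2$, and hence
$\beta\ge(\varepsilon/3)^{2^k}$. All these numbers can be computed with
Lemma~\ref{la:count}.

A set $Y$ is \emph{large} if $\mu(Y)>\eta$. It is \emph{tight} if $Y$ and
$\ov Y$ are large and $\rho(Y)\le\ell$. Complements of tight sets are tight,
and by the definition of $\beta$,
\begin{equation}\label{eq:gap}
\text{no tight set $Y$ satisfies }\beta<\mu(Y)<1-\beta.
\end{equation}
Let $\CB$ be the nonempty family of tight sets of measure $\beta$. We refer to
applications of the next lemma as \emph{uncrossing}.

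\begin{lemma}\label{la:uncross}
If $Y,Y'$ are tight and both $Y\cap Y'$ and $\ov{Y\cup Y'}$ are large, then
$Y\cap Y'$ and $Y\cup Y'$ are tight.
\end{lemma}

\begin{proof}
Both sets are large and have large complements. Since $\beta_{\ell-1}\le\eta$,
both have cut rank at least $\ell$. By submodularity, their cut ranks sum to at
most $2\ell$.
\end{proof}

\begin{lemma}\label{la:trace}
Let $(L,P,R)$ be a partition of $V$ and let $L,R,Y$ be tight. Suppose that $L$,
$R$, $Y\setminus P$ and $\ov Y\setminus P$ all have measure greater than
$2\eta$. Then $L\cup(P\cap Y)$ or $L\cup(P\setminus Y)$ is tight.
\end{lemma}

\begin{proof}
Arrange the intersections of $L,R$ with $Y,\ov Y$ in a $2\times2$ table. Every
row and every column contains a large set, so some diagonal consists of large
sets. After complementing $Y$ if necessary, $L\cap Y$ and $R\setminus Y$ are
large. By uncrossing, the tight sets that contain $L\cap Y$ and avoid
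$R\setminus Y$ are closed under union and intersection. They include $Y$, $L$
and $\ov R$, and therefore $(Y\cup L)\cap\ov R=L\cup(P\cap Y)$.
\end{proof}

\subsection{Small Invariant Families of Cuts}

In two situations we find a small invariant family of cuts directly.

\begin{lemma}\label{la:few}
If $\beta\le1/3$, then $|\CB|<2/\beta$.
\end{lemma}

\begin{proof}
Suppose distinct $Y,Y'\in\CB$ have a large intersection. Then
$\beta<\mu(Y\cup Y')<2\beta\le1-\beta$, and $Y\cup Y'$ is tight by uncrossing.
This contradicts \eqref{eq:gap}. So any two members of $\CB$ meet in measure at
most $\eta$. If $\CB$ had $q=\lceil2/\beta\rceil\le3/\beta$ distinct members,
their union would have measure at least
$q\beta-q^2\eta/2\ge2-5\varepsilon>1$.
\end{proof}

Let $d(x,y)$ be the fraction of the sets in $\CB$ that contain exactly one of
$x$ and $y$. This is a pseudometric on $V$. Although $\CB$ may be exponentially
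large, we can compute $d$ with Lemma~\ref{la:count}. Let $r=10^{-5}$, and call
$x$ \emph{heavy} if the ball $\{y\mid d(x,y)\le r\}$ has measure at least
$1/2000$.

\begin{lemma}\label{la:heavy}
Suppose that $\beta>1/3$ and that there is a heavy vertex. Given $d$, we can
compute in polynomial time an invariant nonempty family of at most $2000$
nonempty proper subsets of $V$, each of cut rank at most $5\ell$.
\end{lemma}

\begin{proof}
Join two heavy vertices if their distance is at most $2r$. Non-adjacent heavy
vertices have disjoint balls, so this auxiliary graph has no independent set of
size $2001$. It therefore has at most $2000$ components, and its shortest paths
have at most $4000$ vertices. So $d(x,y)\le0.08$ within each component.

Fix a component $K$. Choose $x\in K$ and a member of $\CB$ uniformly and
independently. Let $Y$ be this member or its complement, whichever avoids $x$.
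Then
\[
p(y)\coloneqq\Pr[y\in Y]=\frac1{|K|}\sum_{x\in K}d(x,y).
\]
We have $p\le0.08$ on $K$, while the average of $p$ over $V$ is
$\mathbb E[\mu(Y)]\ge\beta>1/3$. So for $0.1\le t\le0.3$ the set
$\{y\mid p(y)>t\}$ is nonempty and proper. By \eqref{eq:lovasz}, one of these
nested sets has cut rank at most $5\ell$. Let $U_K$ be the largest such set. We
return the family of all $U_K$.
\end{proof}

\subsection{Finding a Flower}

A \emph{flower} is a cyclically ordered partition of $V$ into at least four
\emph{petals}, each of measure greater than $2\eta$, in which every arc is
tight. Here an \emph{arc} is a union of consecutive petals other than
$\emptyset$ and $V$. The \emph{corners} of two sets $P,Y$ are
\[
P\cap Y,\qquad P\setminus Y,\qquad\ov{P\cup Y},\qquad Y\setminus P.
\]
If $P,Y$ are tight and all corners have measure greater than $2\eta$, then by
uncrossing the corners form a flower in this order.

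\begin{lemma}\label{la:flower}
Suppose that $\beta>1/3$ and that no vertex is heavy. Then there is a flower
with $100$ petals in which every arc of $j$ petals has measure within $0.001$
of $j/100$.
\end{lemma}

\begin{proof}
We first show that tight sets of moderate size are crossed.

\begin{claim}\label{cl:cross}
If $P$ is tight and $0.001\le\mu(P)\le\beta$, then there is a $Y\in\CB$ such
that all corners of $P,Y$ have measure greater than $2\eta$.
\end{claim}

\begin{proof}
Suppose that for each $Y\in\CB$, one of $P\cap Y$ and $P\setminus Y$ has
measure at most $2\eta$. Then each $Y$ separates at most a fraction
$4000\eta<r/2$ of the ordered pairs of vertices of $P$. So some $x\in P$ has
average distance less than $r/2$ to $P$. At least half of $P$ is then within
distance $r$ of $x$, and $x$ is heavy, a contradiction.

Hence for some $Y\in\CB$ both $P\cap Y$ and $P\setminus Y$ have measure greater
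than $2\eta$. As $\mu(Y),\mu(\ov Y)\ge\mu(P)$, we also have
$\mu(Y\setminus P)\ge\mu(P\setminus Y)$ and
$\mu(\ov Y\setminus P)\ge\mu(P\cap Y)$.
\end{proof}

Applying Claim~\ref{cl:cross} to some $P\in\CB$ gives a flower with four
petals. Each of them is a proper subset of $P$ or $\ov P$, so it has measure at
most $\beta$ by \eqref{eq:gap}.

Now let $(P_1,\dots,P_q)$ be a flower whose petals have measure at most
$\beta$, and suppose $\mu(P_1)\ge0.001$. Claim~\ref{cl:cross} splits $P_1$ into
two tight sets $A,B$ of measure greater than $2\eta$. Apply
Lemma~\ref{la:trace} with $L=P_2$ and $P=P_1$. After possibly exchanging $A$
and $B$, the set $A\cup P_2$ is tight. For $2\le j\le q$, the tight sets
$A\cup P_2$ and $P_2\cup\dots\cup P_j$ both contain $P_2$ and avoid $B$, so
their union is tight. Up to complements, these unions and $A$ are all the new
arcs of $(B,A,P_2,\dots,P_q)$. So this is again a flower.

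Repeating this step, we reach a flower whose petals all have measure less than
$0.001$. We go around it once. For $i=1,\dots,100$, we cut it at the first
boundary between petals at which the accumulated measure is at least $i/100$.
Merging the petals between consecutive cuts gives the required flower.
\end{proof}

A flower is an \emph{anemone} if all nonempty proper unions of petals are
tight, and a \emph{daisy} if the arcs are the only tight unions of petals. The
following dichotomy is known~\cite{AikinO08,ClarkW13}. We include a proof for
our setting.

\begin{lemma}\label{la:dichotomy}
Every flower is an anemone or a daisy.
\end{lemma}

\begin{proof}
Join two petals if their union is tight. This graph contains the cycle of all
petals. Suppose a tight union $Y$ of petals is not an arc. Take a maximal arc
that avoids $Y$, and extend it by one petal at each end. Uncrossing the result
with $Y$ shows that the two added petals form a chord of the cycle.

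If a petal $P$ has three neighbours $A,B,C$, then uncrossing shows first that
$P\cup A\cup B$ is tight, and then that
$(P\cup A\cup B)\cap\ov{P\cup C}=A\cup B$ is tight. So the neighbours of a
petal of degree at least three form a clique, and they have degree at least
three themselves. Since the graph is connected, it is complete. Uncrossing
pairs with a common petal now shows that the flower is an anemone.
\end{proof}

\subsection{Frames}

Let $\CS$ be the family of tight sets $Y$ with $1/3\le\mu(Y)\le2/3$, and let
$\CA$ be the partition of $V$ into the atoms of $\CS$. This partition is
invariant, and it can be computed with Lemma~\ref{la:count}.

A \emph{frame} is a flower $(Q_i)_{i\in\mathbb Z_4}$ whose four petals have
measure at most $0.3$. Each of its petals has measure at least $0.1$, and the
union of two petals has measure between $0.4$ and $0.6$. A graph may have very
many frames. The point of the next lemma is that all of them lead to the same
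partition.

\begin{lemma}\label{la:frame}
Given a frame, we can compute a hierarchy on $V$ of width at most $2\ell$ whose
set of leaves is $\CA$, in time $2^{2^{O(k^2)}}n^{O(1)}$. The construction is
invariant for the graph together with the frame. If the frame is an anemone,
then every union of members of $\CA$ has cut rank at most $8\ell$.
\end{lemma}

\begin{proof}
Let $\CL_i=\{A\subseteq Q_i\mid Q_{i-1}\cup A\text{ is tight}\}$. This family
contains $\emptyset$ and $Q_i$. By uncrossing, it is closed under union and
intersection. A difference of two of its members is a difference of two tight
sets, and so has cut rank at most $2\ell$.

\begin{claim}
The members of $\CA$ are exactly the atoms of the four families $\CL_i$.
\end{claim}

\begin{proof}
The sets $Q_i\cup Q_{i+1}$ belong to $\CS$, so every member of $\CA$ lies in
one petal. Let $x,y\in Q_i$. If some $Y\in\CS$ separates them, we apply
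Lemma~\ref{la:trace} with $L=Q_{i-1}$ and $P=Q_i$. This is possible because
$1/3-0.3>2\eta$. It gives a member of $\CL_i$ that separates $x$ and $y$.

Conversely, suppose $A\in\CL_i$ separates $x$ and $y$. The tight set
$Q_{i-1}\cup A$ has measure at most $0.6$. If its measure is at least $1/3$, it
belongs to $\CS$. Otherwise $Q_{i-2}\cup Q_{i-1}\cup A$ belongs to $\CS$,
because it is tight by uncrossing and its measure lies between $0.4$ and
$1/3+0.3$.
\end{proof}

Order the atoms of $\CL_i$ by putting $A\le A'$ if every member of $\CL_i$ that
contains $A'$ also contains $A$. This partial order can be computed with
Lemma~\ref{la:count}. The union of all atoms $A\le A'$ is the least member of
$\CL_i$ that contains $A'$. Hence the union of any downward closed set of atoms
belongs to $\CL_i$.

Let $D_{i,1}$ be the union of the minimal atoms, $D_{i,2}$ the union of the
minimal ones among the rest, and so on. Put
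$E_{i,j}=D_{i,1}\cup\dots\cup D_{i,j}$ and $E_{i,0}=\emptyset$. Our hierarchy
consists of $V$, the nonempty sets $E_{i,j}$ and $D_{i,j}$, and the atoms. A
union of children of one member is a union of petals, a set $E_{i,j}$, or a
union $U$ of atoms within one $D_{i,j}$. In the last case, $U$ is the
difference of the members $E_{i,j-1}\cup U$ and $E_{i,j-1}$ of $\CL_i$. In all
cases the cut rank is at most $2\ell$.

Finally, suppose the frame is an anemone and $A\in\CL_i$. Starting from
$A\cup Q_{i-1}$, take the union with $Q_{i-1}\cup Q_{i+1}$, then the
intersection with $Q_i\cup Q_{i+1}$, and then the union with
$Q_{i+1}\cup Q_{i+2}$. In each step, the two sets contain a common petal and
avoid a common petal. So the result $A\cup Q_{i+1}\cup Q_{i+2}$ is tight. Its
complement shows that $Q_i\setminus A\in\CL_i$. Thus $\CL_i$ is closed under
complement and contains all unions of its atoms. Every union of members of
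$\CA$ is therefore a union of four sets of cut rank at most $2\ell$.
\end{proof}

It remains to describe some frame of a daisy by a constant number of vertices.
Let $J(x,y,z)$ be the intersection of all members of $\CS$ that contain $x,y,z$,
or $V$ if there is no such member. This set can be computed with
Lemma~\ref{la:count}. The idea is that a half circle is determined by its two
ends and its midpoint.

\begin{lemma}\label{la:daisy}
If the flower of Lemma~\ref{la:flower} is a daisy, then there are vertices
$y_1,\dots,y_4$ such that the corners of $J(y_1,y_2,y_3)$ and $J(y_2,y_3,y_4)$
form a frame.
\end{lemma}

\begin{proof}
Let the petals be $P_i$ for $i\in\mathbb Z_{100}$, and write
$P[i,j]=P_i\cup\dots\cup P_j$. We say that $Y$ \emph{fills} a petal $P$ if
$P\setminus Y$ is not large. In that case $P\cap Y$ is large.

\begin{claim}\label{cl:alternate}
There are no tight set $Y$ and distinct indices $a,b,c,e$ in cyclic order such
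that $P_a\cap Y$, $P_b\setminus Y$, $P_c\cap Y$ and $P_e\setminus Y$ are all
large.
\end{claim}

\begin{proof}
Suppose otherwise, and process the petals $P$ one by one. If $P\cap Y$ is large
and $P\notin\{P_b,P_e\}$, replace $Y$ by $Y\cup P$. Otherwise $P\setminus Y$ is
large and $P\notin\{P_a,P_c\}$, and we replace $Y$ by $Y\cap\ov P$. The four
sets in the claim stay large, and $Y$ stays tight by uncrossing. We end with a
tight union of petals that is not an arc.
\end{proof}

\begin{claim}\label{cl:representative}
Each $P_i$ has a vertex $x_i$ such that every $Y\in\CS$ containing $x_i$ fills
$P_{i-1}$ or $P_{i+1}$.
\end{claim}

\begin{proof}
Suppose that each $x\in P_i$ lies in a set $Y_x\in\CS$ that fills neither
petal. Let $R$ be the complement of $P[i-1,i+1]$. Then
$\mu(Y_x\cap R)\ge1/3-0.031$, and both sets $P_{i\pm1}\setminus Y_x$ are large.
So $Y_x\cup R$ is tight, and it stays tight when we intersect it with
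$\ov{P_{i-1}}$ and then with $\ov{P_{i+1}}$. The resulting sets
$R\cup(Y_x\cap P_i)$ all contain $R$ and avoid $P_{i-1}$. Hence their union
$R\cup P_i$ is tight. But it is not an arc.
\end{proof}

Fix $a\in\{0,25\}$. Let $\CJ$ be the family of members of $\CS$ that contain
$x_a$, $x_{a+25}$ and $x_{a+50}$. Note that $P[a,a+50]\in\CJ$.

Let $Y\in\CJ$. By Claim~\ref{cl:representative}, it fills a petal next to each
of $P_a$, $P_{a+25}$ and $P_{a+50}$. Deleting these three filled petals leaves
two arcs of at most $26$ petals each, and a third arc contained in
$P[a+50,a+100]$. By Claim~\ref{cl:alternate}, all petals that $Y$ does not fill
lie in one of these arcs. This must be the third arc, since otherwise
$\mu(\ov Y)\le0.261+100\eta<1/3$. So $Y$ fills $P_{a+1},\dots,P_{a+49}$.

For $Y,Y'\in\CJ$ it follows that $\mu(Y\cap Y')\ge0.489-98\eta>0.48$, and thus
$\mu(Y\cup Y')<4/3-0.48<0.9$. By uncrossing, $Y\cap Y'\in\CJ$. Therefore
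$J_a\coloneqq J(x_a,x_{a+25},x_{a+50})$ belongs to $\CJ$. In particular, it is
tight, lies in $P[a,a+50]$, and fills $P_{a+1},\dots,P_{a+49}$.

Up to sets of measure at most $100\eta$, the four corners of $J_0,J_{25}$ are
contained in $P[25,50]$, $P[0,25]$, $P[75,100]$ and $P[50,75]$, respectively.
So each has measure at most $0.261+100\eta<0.3$, and hence at least $0.1$. Thus
they form a frame, and we can take $x_0,x_{25},x_{50},x_{75}$ as our vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:division}]
If $\beta\le1/3$, we list $\CB$ by deciding the membership of one vertex after
another, discarding partial assignments for which Lemma~\ref{la:count} finds no
extension. We return $\FD(\CB)$. By Lemma~\ref{la:few}, it has width at most
$2k/\beta$ and at most $\lfloor2/\beta\rfloor!$ hierarchies.

If $\beta>1/3$ and there is a heavy vertex, we return $\FD(\CU)$ for the family
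$\CU$ of Lemma~\ref{la:heavy}. Its width is at most $10^4k$.

Otherwise we test, for all $(y_1,\dots,y_4)\in V^4$, whether the corners of
$J(y_1,y_2,y_3)$ and $J(y_2,y_3,y_4)$ form a frame. If some test succeeds, we
return the hierarchies that Lemma~\ref{la:frame} gives for all frames found.
They form a division with parts $\CA$ and width at most $2k$.

If no test succeeds, the flower of Lemma~\ref{la:flower} is an anemone by
Lemmas~\ref{la:dichotomy} and~\ref{la:daisy}. Merging its petals in consecutive
groups of $25$ gives a frame that is an anemone. So the single hierarchy
$\{V\}\cup\CA$ is a division of width at most $8k$ by Lemma~\ref{la:frame}, and
we return it. The flower itself is never computed.

All case distinctions and outputs are invariant. The bounds on width and time
follow from Lemma~\ref{la:count} and $1/\beta\le2^{2^{O(k)}}$.
\end{proof}

\section{Canonisation in Fixed-Parameter Time}\label{sec:canon}

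\subsection{Controlling the Cut Rank}

If we only applied Theorem~\ref{thm:division} recursively, the cut rank in $G$
could grow at every level. We prevent this with a different division for sets
of large cut rank. It is based on minimum cuts, as are the corresponding steps
in~\cite{OumS06,LokshtanovPPS17,GroheS15}.

\begin{lemma}\label{la:boundary}
Let $\rw(G)\le k$, and let $X\subseteq V$ satisfy $3k<\rho(X)\le w$. In time
$2^{2^{O(w^2)}}n^{O(1)}$ we can compute a division of $X$ that has width at
most $\rho(X)$ and is invariant for $(G,X)$.
\end{lemma}

\begin{proof}
Let $W\subseteq\mathbb F_2^X$ be the row space of $M[\ov X,X]$, and let $L,R$
be two fixed sets of $k+1$ new indices each. A \emph{probe} is a matrix $N$
with rows $L\cup X$ and columns $R\cup X$ such that $N[X,X]=M[X,X]$, the rows
of $N[L,X]$ are linearly independent elements of $W$, and so are the columns of
$N[X,R]$. There are $2^{O(w^2)}$ probes. For each of them, the function
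\[
g_N(A)=\rk N[L\cup A,\,R\cup(X\setminus A)]\qquad(A\subseteq X)
\]
is submodular by \eqref{eq:rank}, and $g_N(\emptyset)=g_N(X)=k+1$. Let $\CU$
consist of the least minimisers of those $g_N$ whose minimum is at most $k$.
This is an invariant family of nonempty proper subsets of $X$.

To see that $\CU$ is nonempty, choose a set $U\subseteq\ov X$ of $3k+1$
vertices with independent rows in $M[\ov X,X]$. By Lemma~\ref{la:balanced},
there is a set $Y$ with $\rho(Y)\le k$ such that $U\cap Y$ and $U\setminus Y$
both have at least $k+1$ elements. Identify $L$ with a subset of $U\cap Y$ and
$R$ with a subset of $U\setminus Y$. Then $N=M[L\cup X,R\cup X]$ is a probe,
and $g_N(X\cap Y)\le\rho(Y)\le k$.

Now let $A$ minimise some $g_N$, and let $Z\subseteq X$. Extend $N$ by columns
$\ov X$, putting $N[X,\ov X]=M[X,\ov X]$ and $N[L,\ov X]=0$. The columns of
$N[X,R]$ are spanned by those of $N[X,\ov X]$. Hence
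$\rk N[S,R\cup\ov S]=\rho(S)$ for all $S\subseteq X$. Applying \eqref{eq:rank}
to $N[L\cup A,R\cup(X\setminus A)]$ and $N[Z,R\cup\ov Z]$ gives
\[
g_N(A)+\rho(Z)\ge\rho(Z\cap A)+g_N(A\cup Z)\ge\rho(Z\cap A)+g_N(A).
\]
So $\rho(Z\cap A)\le\rho(Z)$. The set $X\setminus A$ is a minimiser for the
transposed probe, so also $\rho(Z\setminus A)\le\rho(Z)$. By induction, all
members of all hierarchies of $\FD(\CU)$ have cut rank at most $\rho(X)$. We
return $\FD(\CU)$, which has at most $|\CU|!$ hierarchies.
\end{proof}

\subsection{Nodes with Many Children}

Next we describe the edges between the children of a member of a hierarchy.
Grohe and Schweitzer~\cite{GroheS15} studied this situation under the name
\emph{partition rank}. The following form of the description allows us to
handle the children by sorting.

\begin{lemma}\label{la:partition}
Let $\CQ$ be a partition of the vertex set of a graph such that every union of
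parts has cut rank at most $w$, where $w\ge1$. In time $2^{O(w^2)}n^{O(1)}$ we
can compute an invariant equivalence relation $\sim$ with $2^{O(w)}$ classes
such that
\begin{enumerate}
\item $u\approx_Qv$ implies $u\sim v$, for every $Q\in\CQ$, and
\item the adjacency of two vertices in different parts depends only on their
$\sim$-classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(v)$ be the part containing $v$. A \emph{witness} in a subfamily
$\CR\subseteq\CQ$ is a pair of sets $A,B\subseteq\bigcup\CR$ such that $M[A,B]$
is square and nonsingular, and no part meets both $A$ and $B$. We allow
$A=B=\emptyset$. The \emph{size} $|A|$ of a witness is at most $w$. Let
$h(\CR)$ be the maximum size of a witness in $\CR$.

Suppose that a witness $(A,B)$ cannot be extended within $\CR$ by one row and
one column. Let $u,v$ lie in different parts of $\CR$, both disjoint from
$A\cup B$. Then $M[A\cup\{u\},B\cup\{v\}]$ is singular, which means that
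\begin{equation}\label{eq:schur}
M[u,v]=M[u,B]\,M[A,B]^{-1}M[A,v].
\end{equation}

\medskip\noindent\textit{Removing exceptional parts.}
Start with $\CR=\CQ$. Call a set of at most four parts \emph{critical} if
deleting it decreases $h(\CR)$ and it is minimal with this property. Given a
proper subset of a critical set, some maximum witness avoids it, and the
critical set contains one of the at most $2w$ parts met by this witness. A
search tree of depth four thus shows that there are at most $(2w)^4$ critical
sets.

Delete all parts that belong to critical sets, and repeat until there are no
critical sets. Every round decreases $h(\CR)$, so at most $64w^5$ parts are
deleted. The final family $\CR$ is invariant, and any four parts are avoided by
some maximum witness in $\CR$.

\medskip\noindent\textit{The equivalence relation.}
For each deleted part $Q$, the $\approx_Q$-classes become classes of $\sim$.
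For $u,v\in\bigcup\CR$, put $u\sim v$ if they agree outside $Q(u)\cup Q(v)$.
Then (1) holds.

For transitivity, let $u\sim v\sim x$ in $\bigcup\CR$, and let
$z\notin Q(u)\cup Q(x)$. If $z\notin Q(v)$, then $M[u,z]=M[v,z]=M[x,z]$.
Otherwise take a maximum witness that avoids the parts of $u,v,x$. These three
vertices agree on $B$, so $M[u,z]=M[x,z]$ by \eqref{eq:schur}.

For (2), let $u\sim u'$ and $v\sim v'$, where $Q(u)\ne Q(v)$ and
$Q(u')\ne Q(v')$. If $Q(u)$ was deleted, then $Q(u')=Q(u)$ and
$M[u,v]=M[u',v]=M[u',v']$. The case that $Q(v)$ was deleted is symmetric.
Otherwise apply \eqref{eq:schur} with a maximum witness that avoids all four
parts.

To count the classes, fix a maximum witness, and let $U$ be the union of the
parts of $\CR$ that it avoids. By \eqref{eq:schur}, $u\approx_Uv$ implies
$u\sim v$. So $U$ meets at most $2^w$ classes. By (1), so does each of the at
most $64w^5+2w$ parts outside $U$.

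\medskip\noindent\textit{Running time.}
It suffices to compute $h(\CR)$ for any given $\CR$. Greedily find a witness in
$\CQ$ that cannot be extended, and let $U$ be the union of the parts it avoids.
Colour $U$ by $\approx_U$ and each other part $Q$ by $\approx_Q$, using
separate colours. There are at most $(2w+1)2^w$ colours, and by
\eqref{eq:schur} they determine adjacency between different parts.

For each colour, mark one vertex of this colour in each of $w+1$ parts of
$\CR$, or in all parts of $\CR$ containing the colour if there are fewer. In a
witness in $\CR$, any vertex of $A$ can be replaced by a marked vertex of the
same colour whose part avoids $B$. This does not change the matrix. The same
holds with $A$ and $B$ exchanged. So some maximum witness consists of marked
vertices, and we find it by trying $2^{O(w^2)}$ candidates.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:fpt}]
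Let $w=3k+w_0(k)$. Starting with $X=V$, we compute a division of $X$ and
continue recursively with each of its parts, until we reach singletons. If
$\rho(X)\le3k$, we apply Theorem~\ref{thm:division} to $G[X]$. By
\eqref{eq:induced}, the resulting division has width at most $w$ in $G$. If
$3k<\rho(X)\le w$, we apply Lemma~\ref{la:boundary}. In both cases the width is
at most $w$, so all parts again have cut rank at most $w$. The construction is
invariant. The sets $X$ that it visits form a tree with $n$ leaves in which
every inner node has at least two children, so there are fewer than $2n$ of
them.

A \emph{labelling} of a set $Z$ is a numbering of its $\approx_Z$-classes by an
initial segment of the positive integers. We regard it as a second colouring of
$G[Z]$. A \emph{table} for $Z$ stores, for each labelling $\lambda$, a linear
order of $Z$ and the resulting ordered copy of $(G[Z],\lambda)$. We compute
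tables bottom-up for all visited sets $X$, and on the way for all members of
each hierarchy in the division of $X$.

We maintain that the stored \emph{copies} are invariant: under an isomorphism
between two input graphs, corresponding table entries hold identical copies.
The stored orders need not correspond. Tables for singletons are trivial, and
the leaves of a hierarchy take their tables from the recursion.

Consider a member $Z$ of a hierarchy whose children $Z_1,\dots,Z_s$ already
have tables. Apply Lemma~\ref{la:partition} to $G[Z]$ and the partition into
children, obtaining $\sim$. Fix a labelling $\lambda$ of $Z$. For every
numbering $\nu$ of the $\sim$-classes, we do the following.
\begin{enumerate}
\item For each $i$ and each labelling $\lambda_i$ of $Z_i$, use the stored
order to form an ordered copy of $(G[Z_i],\lambda,\nu)$. Let $C_i$ be the least
of these copies, and keep an order of $Z_i$ that produces it.
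\item Sort the children by $C_i$, breaking ties arbitrarily, and concatenate
their orders. This gives an ordered copy of $(G[Z],\lambda)$.
\end{enumerate}
We store the least copy obtained over all $\nu$, together with its order.

On $Z_i$, the relation $\approx_{Z_i}$ refines both $\approx_Z$ and $\sim$. So
each copy in step (1) is determined by the stored copy for $\lambda_i$ and by
the map from values of $\lambda_i$ to values of $(\lambda,\nu)$. Hence $C_i$ is
invariant. By Lemma~\ref{la:partition}(2), the copy in step (2) is determined
by the sorted list of the $C_i$ and by the rule that gives the adjacency
between different children in terms of $\nu$. It therefore does not depend on
how ties are broken. Since we try all $\nu$, the stored copy is invariant.

Once all hierarchies in the division of $X$ have been processed, we keep for
each labelling of $X$ the least copy found in any of them. This is the table
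for $X$. The set $V$ has only one labelling. Its table entry is an invariant
ordered copy of $G$, that is, a canonical form.

There are fewer than $2n$ divisions. Each has at most $n^4+2^{2^{O(w^2)}}$
hierarchies, and each hierarchy has fewer than $2n$ members. For each member we
try $2^{2^{O(w)}}$ pairs $(\lambda,\nu)$, and for each of its children
separately we try $2^{2^{O(w)}}$ labellings. Together with the time for
computing the divisions, and since $w=2^{2^{O(k)}}$, this gives the stated
bound.
\end{proof}

\section{Conclusions}

We have shown that graphs of rank width $k$ have Weisfeiler-Leman dimension at
most $2k+3$, and that they can be canonised in time $F(k)\cdot n^{O(1)}$.

The optimal dimension remains unknown. For $k\ge4$ it now lies between
$\lfloor k/2\rfloor$ and $2k+3$. Our proof still pebbles bases for both
children of a node at the same time, and it would be interesting to know
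whether this can be avoided.

The function $F$ is very large. Two of its four exponentials come from the
thresholds used to choose $\ell$. Does Theorem~\ref{thm:division} hold with a
width that is polynomial in $k$? Is there an isomorphism test with running time
$2^{k^{O(1)}}n^{O(1)}$, as there is for tree width~\cite{LokshtanovPPS17}? Our
results also do not give a bound of $n^{\operatorname{polylog}(k)}$ that holds
uniformly when $k$ grows with $n$.

\appendix

\section{Counting Cuts of Small Rank}\label{sec:counting}

\begin{proof}[Proof of Lemma~\ref{la:count}]
The algorithm of Oum and Seymour~\cite{OumS06} computes, in time
$2^{O(k)}n^{O(1)}$, a rank decomposition $(T,\gamma)$ in which all sets have
cut rank at most $3k+1$. This decomposition is not invariant, but the number we
compute does not depend on it.

Let $X=\gamma(t)$ and $Y\subseteq X$. Take a tuple $\bar u$ over $Y$ and a
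tuple $\bar v$ over $X\setminus Y$, each of length between $0$ and $k+1$. Their
\emph{pattern} consists of the matrix $(M[u_i,v_{i'}])_{i,i'}$ and the
$\approx_X$-classes of all entries of the two tuples. The \emph{profile} of $Y$
at $t$ is the set of all patterns obtained in this way. There are $2^{O(k^2)}$
possible patterns, and hence $2^{2^{O(k^2)}}$ possible profiles.

Let $X_1,X_2$ be the sets at the children of $t$. The adjacency of $u\in X_1$
and $v\in X_2$ is determined by the $\approx_{X_1}$-class of $u$ and the
$\approx_{X_2}$-class of $v$. Moreover, $\approx_{X_i}$ refines $\approx_X$ on
$X_i$. So the profile of $Y$ can be computed from the profiles of $Y\cap X_1$
and $Y\cap X_2$, by interleaving two patterns in all possible ways.

For each node, profile and size, we count the sets $Y$ with this profile and
size that satisfy $A\cap X\subseteq Y\subseteq X\setminus B$. At a leaf there
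are at most two such sets. At an inner node, each count is a sum of products of
counts at the two children. All numbers have at most $n+1$ bits. At the root,
$\rho(Y)\le j$ holds if and only if all matrices in the profile of $Y$ have
rank at most $j$, because $j+1\le k+1$. Adding the corresponding counts for
size $s$ gives the result.
\end{proof}

\end{document}
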